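# Global well-posedness and exponential mixing for the conservative stochastic Cahn–Hilliard equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalised Cahn–Hilliard equation driven by the divergence of space-time white noise is globally well posed on $\mathbb T^3$, for all data in $\mathcal C^{-\alpha}$ with $\frac12<\alpha<1$. Solutions come down from infinity. They converge exponentially fast in total variation to the $\Phi^4_3$ measure with prescribed mean. This extends the two-dimensional theorem of Röckner, Yang and Zhu to dimension three. In dimension two the same method treats nonlinearities of every odd degree.

## 1. Introduction

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, with normalised Lebesgue measure. We study the renormalised form of "Model B",
$$\partial_tX=\Delta(-\Delta X+X^3+\sigma X)+\sqrt2\,\operatorname{div}\xi ,\tag{1}$$
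where $\sigma\in\mathbb R$, $\xi=\partial_tW$, and $W$ is a two-sided cylindrical Wiener process on $L^2(\mathbb T^d;\mathbb R^d)$. The spatial mean of $X$ is conserved.

### Previous results

For $d=2$, Röckner, Yang and Zhu [RYZ] proved global well-posedness for mean-zero data in $H^{-1}$, invariance of the $\Phi^4_2$ measure, and exponential ergodicity. Yamazaki [Y] gave another global theory, with fractional Sobolev bounds. Zeng, Fan and Zhang [ZFZ] treated general cubic nonlinearities, proved higher regularity and constructed a random attractor. All these results are two-dimensional and cubic.

For $d=3$, regularity structures give local solutions [H]. Ghafari [G] developed a paracontrolled local theory for the equally singular equation with non-conservative noise in $d=5$. To my knowledge, no global result for (1) was known in $d=3$.

The global bounds for the non-conservative $\Phi^4_3$ equation in [MW, GH, MoW] use $L^p$ estimates or the maximum principle. Neither is available for (1), as discussed in [Y]. The $H^{-1}$ energy estimate of [RYZ] is supercritical in three dimensions.

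### Results

Let $\|\cdot\|_s$ be the $B^s_{\infty,\infty}$ norm, $\mathcal C^s$ the closure of the smooth functions in that norm, and $\mathcal C^s_m$ the subset with mean $m$.

Fix a smooth even $\chi:\mathbb R^d\to[0,1]$ equal to $1$ on $\{|k|\le\frac12\}$ and to $0$ on $\{|k|\ge1\}$. Cutoffs $N,L$ are always powers of two. Set
$$P_N=\chi(D/N),\qquad \Gamma_N(k)=\mathbf 1_{k\ne0}\frac{\chi(k/N)^2}{|k|^{2}},$$
$$a_N=\sum_k\Gamma_N(k),\qquad b_N=6\sum_{k_1+k_2+k_3=0}\Gamma_N(k_1)\Gamma_N(k_2)\Gamma_N(k_3).$$
With $c_N=\sigma-3a_N+b_N$, let $X_N(t,x)$ solve
$$dX_N=-\Delta^2X_N\,dt+\Delta P_N\big[(P_NX_N)^3+c_NP_NX_N\big]dt+\sqrt2\operatorname{div}dW,\qquad X_N(0)=x.\tag{2}$$
Let $\mu^m$ be the Gaussian measure with spatial mean $m$ and covariance $(-\Delta)^{-1}$ on the non-zero modes. The cutoff $\Phi^4_3$ measure with mean $m$ is
$$\nu^m_N(d\phi)\propto\exp\Big(-\int \tfrac14(P_N\phi)^4+\tfrac12c_N(P_N\phi)^2\Big)\mu^m(d\phi).$$

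**Theorem 1.** Let $d=3$, $\sigma\in\mathbb R$ and $\frac12<\alpha<1$.

1. Almost surely, for every $x\in\mathcal C^{-\alpha}$, there is a unique solution $X(\cdot,x)\in C([0,\infty);\mathcal C^{-\alpha})$ starting from $x$, in the sense of Definition 5. On bounded sets of $(t,x)$, it is Lipschitz in $x$ and is the uniform limit of $X_N$. It does not depend on $\chi$.
2. For all $m\in\mathbb R$ and $1\le r<\infty$,
$$\sup_{t>0}\ \mathbb E\sup_{x\in\mathcal C^{-\alpha}_m}\big((1\wedge t)^2\|X(t,x)\|_{-\alpha}\big)^r<\infty .$$
3. The transition semigroup $\mathcal P_t$ on $\mathcal C_m^{-\alpha}$ is strong Feller and has a unique invariant probability measure $\nu^m$. There are $C,c>0$ such that
$$\sup_{x\in\mathcal C^{-\alpha}_m}d_{TV}(\mathcal P_t(x,\cdot),\nu^m)\le Ce^{-ct}.$$
4. The measures $\nu_N^m$ converge weakly to $\nu^m$, and $\nu^m$ is reversible.

The endpoint $\mathcal C^{-1}$ is critical for the scaling $X\mapsto\lambda X(\lambda^4t,\lambda x)$.

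**Theorem 2.** Let $d=2$, let $f$ be a monic polynomial of odd degree $n\ge3$, and let $0<\alpha\le1/n$. Replace the bracket in (2) by the Wick polynomial ${:}f(P_NX_N){:}$ with variance $a_N$, and use its primitive in $\nu_N^m$. Then all four assertions of Theorem 1 hold.

Moreover, almost surely, for every $x\in H^{-1}$ there is a unique $X\in C([0,\infty);H^{-1})$ with $X(0)=x$ that is a solution on each $[s,\infty)$, $s>0$. For fixed mean $m$, the solution map from $H^{-1}$ to $C([0,T];H^{-1})$ is globally Lipschitz. The suprema in assertions 2 and 3 may be taken over all $x\in H^{-1}$ of mean $m$.

The rate $t^{-2}$ is not optimised, and infinite volume is not treated.

### Method

The new argument is in Section 5 and has two ingredients.

First, a solution of size $M$ is shadowed, up to tiny jumps, by solutions of (2) with cutoff $L\approx M^p$. The energy estimate at cutoff $L$ diverges only like $L^\varepsilon$, for every $\varepsilon>0$. This is negligible compared with $M$.

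Second, we test the equation against the solution's own past. This shows that forward time averages of the energy exceed its present value by at most a factor close to one. That property improves itself to an almost pointwise-in-time $H^1$ bound, which is subcritical.

Solution-dependent frequency cutoffs appear in [GH, HR]. Our energy inequality is a perturbed evolution variational inequality [AGS]. Sections 3 and 4 adapt [DD, CC, MW, MWX] and are included because we need quantitative statements. The control in Section 6 comes from Hairer and Mattingly [HM], and the route to mixing follows [TW].

## 2. Tools

Until Section 7, $d=3$. Write $\langle k\rangle=1+|k|$, $S_t=e^{-t\Delta^2}$ and $P_\infty=\mathrm{Id}$. Let $\Delta_j$ be the Littlewood–Paley blocks and $fg=f\prec g+f\circ g+f\succ g$ Bony's decomposition. We use the following standard facts [BCD, GIP].

* $\|f\prec g\|_s\lesssim\|f\|_{L^\infty}\|g\|_s$, and $\|f\prec g\|_{r+s}\lesssim\|f\|_r\|g\|_s$ if $r<0$.
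* $\|f\circ g\|_{r+s}\lesssim\|f\|_r\|g\|_s$ if $r+s>0$.
* The map $\operatorname{com}(f,g,h)=(f\prec g)\circ h-f(g\circ h)$ extends boundedly from $\mathcal C^r\times\mathcal C^s\times\mathcal C^{s'}$ to $\mathcal C^{r+s+s'}$ if $0<r<1$ and $s+s'<0<r+s+s'$.
* For $0<t\le1$ and $0\le a\le4$, we have $\|S_tf\|_{s+a}\lesssim t^{-a/4}\|f\|_s$ and $\|(S_t-1)f\|_s\lesssim t^{a/4}\|f\|_{s+a}$.
* The $P_N$ are uniformly bounded on every $L^p$. For $L\le N\le\infty$ and $a>0$, we have $\|(P_N-P_L)f\|_s\lesssim L^{-a}\|f\|_{s+a}$. For $s=0$ the left side may be replaced by the $L^\infty$ norm.
* $H^1\subset\mathcal C^{-\alpha}\subset H^{-1}$.

We also use the elementary bound on $\mathbb Z^d$
$$\sum_{l+l'=k}\langle l\rangle^{-a}\langle l'\rangle^{-b}\lesssim\langle k\rangle^{d-a-b}\qquad(a,b<d<a+b).\tag{3}$$
Let $\varpi(l,l')\in[0,1]$ be the symbol of $\circ$. It satisfies $\varpi(l,-l)=1$ and $|\nabla_{l'}\varpi|\lesssim\langle l'\rangle^{-1}$. On its support, $\langle l\rangle\sim\langle l'\rangle\gtrsim\langle l+l'\rangle$. If the sum in (3) is restricted to this support, only $a+b>d$ is needed.

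## 3. Stochastic objects

Let $Z(t)=\sqrt2\int_{-\infty}^tS_{t-s}\operatorname{div}dW_s$. It has mean zero, and for $k\neq0$,
$$\mathbb E\,\hat Z(t,k)\overline{\hat Z(s,k)}=|k|^{-2}e^{-|k|^4|t-s|}.$$
Suppress $N$ from the notation and put $\mathcal Jf(t)=\int_{-\infty}^t\Delta PS_{t-s}f(s)\,ds$. Define the stationary processes
$$Z_1=PZ,\qquad Z_2=Z_1^2-a_N,\qquad Z_3=Z_1^3-3a_NZ_1,$$
$$\tilde Y=\mathcal JZ_3,\qquad Y=P\tilde Y,\qquad U=P\mathcal JZ_2,$$
$$\Theta_1=9Z_2\circ U+b_N,\qquad\Theta_2=3Z_2\circ Y+b_NZ_1.$$
Let $\Xi_N$ be the following collection of objects $\tau$, with regularities $|\tau|$.

| $\tau$ | $Z_2$ | $Z_1,\ Z_1Y,\ Z_1Y^2,\ \Theta_2$ | $Z_1\circ Y,\ \Theta_1$ | $\tilde Y,\ Y$ | $U$ |
|---|---|---|---|---|---|
| regularity | $-1$ | $-1/2$ | $0$ | $1/2$ | $1$ |

For $\kappa>0$, let $\|\Xi\|$ be the sum of the norms in $C([0,1];\mathcal C^{|\tau|-\kappa})$, plus the norm of $Y$ in $C^\kappa([0,1];L^\infty)$.

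**Lemma 3.** For every sufficiently small $\kappa>0$ there are $\theta\in(0,\kappa]$, a random variable $K\ge2$ with all moments finite, and a limit $\Xi_\infty$ independent of $\chi$, such that
$$\|\Xi_N\|\le K,\qquad\|\Xi_N-\Xi_L\|\le KL^{-\theta}\qquad(L\le N\le\infty).$$

*Proof.* The objects $Z_1Y$ and $Z_1Y^2$ are controlled by the others, through Bony's decomposition and the identity
$$Z_1\circ Y^2=2Y(Z_1\circ Y)+2\operatorname{com}(Y,Y,Z_1)+Z_1\circ(Y\circ Y).$$
For each remaining object, let $\delta\tau$ be the difference between its values for two cutoffs that both equal $1$ on $\{|k|\le N/2\}$. We claim that, for small $\varepsilon>0$,
$$\mathbb E|\widehat{\delta\tau}(t,k)|^2\lesssim N^{-\varepsilon}\langle k\rangle^{-3-2|\tau|+C\varepsilon}.\tag{4}$$

We expand in Wiener chaos and treat the doubly contracted terms last. In all other terms the cutoff enters only through factors $\chi(l/N)\in[0,1]$. The difference of two such factors is $O((\langle l\rangle/N)^\varepsilon)$. It therefore suffices to replace these factors by $1$ and derive the bound $\langle k\rangle^{-3-2|\tau|}$ from (3). The strict inequalities in (3) survive an $O(\varepsilon)$ change of the exponents.

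*Basic objects.* By (3), $\mathbb E|\hat Z_n(k)|^2\lesssim\langle k\rangle^{n-3}$ for $n=1,2$. For $n=2,3$, integration in time gives
$$\mathbb E|\widehat{\mathcal JZ_n}(k)|^2\lesssim\langle k\rangle^{-4}\sum_{k_1+\dots+k_n=k}\frac{|k|^4}{|k|^4+\sum_i|k_i|^4}\prod_i\langle k_i\rangle^{-2}\lesssim\langle k\rangle^{n-7}.$$
For $n=3$ we bounded the fraction by $C(\langle k\rangle/\langle k_3\rangle)^{1/2}$.

It remains to treat $Z_n\circ P\mathcal JZ_{n'}$ for $(n,n')=(1,3),(2,2),(2,3)$. The target bound is $\langle k\rangle^{n+n'-7}$. We sort the terms by the number of contractions between the two factors.

*No contraction.* Symmetrisation does not increase the norm of a kernel. Hence the variance is at most
$$C\sum_{l+l'=k}\varpi(l,l')\langle l\rangle^{n-3}\langle l'\rangle^{n'-7}\lesssim\langle k\rangle^{n+n'-7}.$$

*One contraction.* Let $l'$ be the total uncontracted frequency in $Z_{n'}$. The Wick product of the uncontracted modes is integrated in time against a measure of total mass at most
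$$C\sum_{\langle i\rangle\gtrsim\langle k\rangle}\langle i\rangle^{-2}\langle l'-i\rangle^{-2}\lesssim(\langle k\rangle+\langle l'\rangle)^{-1}.$$
Apply Minkowski's inequality to the time integral. If $n=1$, then $l'=k$ and the variance is $O(\langle k\rangle^{-2}\langle k\rangle^{-1})$. If $n=2$, the variance is at most
$$C\sum_{l+l'=k}\langle l\rangle^{-2}\langle l'\rangle^{n'-4}\cdot\langle l'\rangle^{-1/2}\langle k\rangle^{-3/2}\lesssim\langle k\rangle^{n'-5}.$$

*Two contractions.* For $k_1,k_2\ne0$ put
$$k_3=k-k_1-k_2,\qquad\Sigma=\sum_{i=1}^3|k_i|^4,\qquad\mu=|k_1|+|k_2|,$$
$$h_k=\varpi(k_1+k_2,k_3)\,\chi(k_3/N)^2\,|k_3|^2/\Sigma.$$
Symmetrising in $k_1,k_2,k_3$ gives
$$b_N=18\sum_{k_1,k_2}\Gamma_N(k_1)\Gamma_N(k_2)h_0=-9\,\mathbb E[Z_2\circ U].$$
Thus $\Theta_1$ has no constant component. The first-chaos component of $\hat\Theta_2(t,k)$ is
$$18\sum_{k_1,k_2}\Gamma_N(k_1)\Gamma_N(k_2)\Big[h_0\hat Z_1(t,k)-h_k\int_0^\infty\Sigma e^{-s\Sigma}\hat Z_1(t-s,k)\,ds\Big].$$
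It vanishes for $k=0$. Uniformly in $N$, we have $|h_k|\lesssim\mu^{-2}$ and $|\nabla_kh_k|\lesssim|k_3|/\Sigma\lesssim\mu^{-3}$. Also
$$\mathbb E|\hat Z_1(t,k)-\hat Z_1(t-s,k)|^2\lesssim|k|^{-2}\min(1,s|k|^4).$$
So the bracket has $L^2(\Omega)$ norm at most $C|k|^{-1}\mu^{-2}\min(1,|k|/\mu)$. The shell $\mu\sim2^j$ therefore contributes at most $C|k|^{-1}\min(1,|k|2^{-j})$.

The summands for the two cutoffs coincide unless $\mu+|k|>N/2$. Hence the difference has $L^2(\Omega)$ norm at most
$$C|k|^{-1}\sum_{j\ge0}\Big(\frac{2^j+|k|}N\Big)^\varepsilon\min(1,|k|2^{-j})\lesssim N^{-\varepsilon}|k|^{-1+2\varepsilon}.$$
This proves (4).

*Conclusion.* Take $\varepsilon$ small compared with $\kappa$. Spatial stationarity, Gaussian hypercontractivity and Besov embedding turn (4) into
$$\|\delta\tau(t)\|_{L^r(\Omega;\mathcal C^{|\tau|-\kappa})}\lesssim_rN^{-\varepsilon/2}\qquad(r<\infty).$$
Each $\tau_N$ is a sum of polynomially many time-averaged products of Ornstein–Uhlenbeck modes. Its time increments in the same norm are thus $O(N^C|t-s|^{1/2})$.

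Interpolating, the increments of $\tau_{2N}-\tau_N$ are $O(N^{-\varepsilon/4}|t-s|^{\varepsilon'})$, with $\varepsilon'>0$ independent of $r$. Kolmogorov's criterion and summation over dyadic $N$ give convergence at a polynomial rate in $C^{\varepsilon'/2}([0,1];\mathcal C^{|\tau|-\kappa})$, with all moments.

Applying this to $Y$ with $\kappa=\frac14$ gives a fixed positive time-Hölder exponent in $L^\infty$. This covers the $C^\kappa$ norm for all small $\kappa$. Independence of $\chi$ also follows from (4). ∎

## 4. Quantitative local theory

Fix $\kappa<\frac1{20}\min(1-\alpha,\alpha-\frac12)$ as in Lemma 3, with the corresponding $\theta$ and $K$. For later use, add a drift $g\in C([0,T];\mathcal C_0^{-\alpha})$ to (2), and write $\|g\|=\sup_t\|g(t)\|_{-\alpha}$. Put
$$X_N=Z+\tilde Y+\psi,\qquad v=P\psi,\qquad u=Y+v.$$
Then (2) becomes
$$\partial_t\psi=-\Delta^2\psi+\Delta PF+g,\qquad F=3Z_2u+3Z_1u^2+u^3+(\sigma+b_N)(Z_1+u).\tag{5}$$
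For finite $N$ this is an ODE on the modes $|k|<N$, and a decoupled linear equation on the other modes.

Let $Jf(t)=\int_0^t\Delta PS_{t-r}f(r)\,dr$. Since $PJZ_2=U-S_tU(0)$, we have $PJ(u\prec Z_2)=u\prec U+D(u)$, where
$$\begin{aligned}D(u)(t)={}&\int_0^t\Big[\Delta P^2S_{t-r}\big(u(r)\prec Z_2(r)\big)-u(t)\prec\Delta P^2S_{t-r}Z_2(r)\Big]dr\\&-u(t)\prec S_tU(0).\end{aligned}$$
Set $w=\psi-3J(u\prec Z_2)$, so that $v=3u\prec U+Pw+3D(u)$. Substituting this into $Z_2\circ v$ gives $F=3u\prec Z_2+G$, with
$$\begin{aligned}G={}&u^3+\sigma u+3Z_1v^2+6(Z_1Y)v+3Z_1Y^2+\Theta_2+\sigma Z_1\\&+3u\succ Z_2+u\Theta_1+9\operatorname{com}(u,U,Z_2)+3Z_2\circ(Pw+3D(u)).\end{aligned}$$
Writing $\psi^{\rm lin}(t)=S_t\psi_0+\int_0^tS_{t-r}g(r)\,dr$, equation (5) is equivalent to
$$w=\psi^{\rm lin}+JG,\qquad\psi=\psi^{\rm lin}+JG+3J(u\prec Z_2).\tag{6}$$
This system also makes sense for $N=\infty$.

Let $\mathcal X^\beta$ consist of the $f\in C([0,T];\mathcal C^{-\alpha})$ with finite norm
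$$\sup_{0<t\le T}\ \sup_{-\alpha\le s\le\beta}t^{\frac{\alpha+s}4}\|f(t)\|_s+\sup_{0<r<t\le T}r^{\frac{\alpha+5\kappa}4}\frac{\|f(t)-f(r)\|_\kappa}{(t-r)^\kappa}.$$
We solve (6) for $(\psi,w)\in\mathcal X:=\mathcal X^{1/2+3\kappa}\times\mathcal X^{1+3\kappa}$.

**Proposition 4.** There are deterministic $C_0,q\ge1$ with the following property. Suppose that
$$R\ge K,\qquad T\le R^{-q},\qquad\|\psi_0\|_{-\alpha}+T\|g\|\le R.$$
Then for each $N\le\infty$, system (6) has a unique solution within distance $1$ of $(\psi^{\rm lin},\psi^{\rm lin})$ in $\mathcal X$. In the norm of $\mathcal X^{1/2+3\kappa}$, and hence in $C([0,T];\mathcal C^{-\alpha})$:

* **(a)** $\|\psi_N\|\le C_0(\|\psi_0\|_{-\alpha}+T\|g\|)+1$.
* **(b)** $\|\psi_N-\psi_N'\|\le C_0\|\psi_0-\psi_0'\|_{-\alpha}$ for two such data with the same $g$.
* **(c)** $\|\psi_N-\psi_L\|\le L^{-\theta}$ for $L\le N\le\infty$ and the same data $(\psi_0,g)$.

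The same holds on any interval $[t_0,t_0+T]\subset[0,1]$.

*Proof.* *Schauder estimate.* Suppose $\beta\ge5\kappa$, $\beta-2<\rho\le2-\alpha$, $0\le\lambda<4$, and $\gamma:=2+\rho+\alpha-\lambda>0$. We claim that
$$\Big\|\int_0^\cdot S_{\cdot-r}f(r)\,dr\Big\|_{\mathcal X^\beta}\lesssim T^{\gamma/4}\sup_tt^{\lambda/4}\|f(t)\|_{\rho-2}.\tag{7}$$
The spatial bounds follow from
$$\int_0^t(t-r)^{-(s+2-\rho)/4}r^{-\lambda/4}dr\lesssim t^{(\gamma-\alpha-s)/4}.$$
They also bound the increment from $r$ to $t$ when $t>2r$. When $t\le2r$, the increment is $S_{t-r}-1$ applied to the value at $r$, plus the integral over $[r,t]$. For the first part use the bound with $s=5\kappa$. The second part is $O(r^{-\lambda/4}(t-r)^{(2+\rho-\kappa)/4})$ in $\mathcal C^\kappa$. This proves (7).

In the same way, $\|\psi^{\rm lin}\|_{\mathcal X^\beta}\lesssim\|\psi_0\|_{-\alpha}+T\|g\|$ for $\beta\le2$.

*The commutator.* Let $(\psi,w)$ have norm $O(R)$. Then for $r<t$,
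$$|u(r,x-y)-u(t,x)|\lesssim R\,r^{-(\alpha+5\kappa)/4}\big(|y|^{4\kappa}+(t-r)^\kappa\big).$$
The same bound holds for the low-frequency parts $u_{<j}$ in the paraproduct. The $j$-th paraproduct summand of the integral in $D(u)$ has frequencies of order $2^j$, and equals
$$\int_0^t\!\int_{\mathbb R^3}k_{t-r,j}(y)\big[u_{<j}(r,x-y)-u_{<j}(t,x)\big]\Delta_jZ_2(r,x-y)\,dy\,dr.$$
Here $k_{t,j}$ is the kernel of $\Delta P^2S_t$, smoothly localised to an annulus of size $2^j$. By scaling, uniformly in $N$,
$$\int|y|^a|k_{t,j}(y)|\,dy\lesssim2^{(2-a)j}e^{-ct2^{4j}}\qquad(a\ge0).$$
We also have $\int_0^te^{-A(t-r)}r^{-a}dr\lesssim A^{-1}t^{-a}$ for $0\le a<1$. So the summand is $O(R^22^{-(1+3\kappa)j}t^{-(\alpha+5\kappa)/4})$. Estimating $u\prec S_tU(0)$ directly, we obtain
$$\|D(u)(t)\|_{1+3\kappa}\lesssim R^2t^{-(\alpha+5\kappa)/4}.\tag{8}$$

*Nonlinear terms.* By Section 2 and (8), each term in the table has $\mathcal C^\rho$ norm $O(R^3t^{-\lambda/4})$.

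| term | $\rho$ | $\lambda$ |
|---|---|---|
| $u\prec Z_2$ | $-1-\kappa$ | $\alpha+\kappa$ |
| $u^3,\ u$ | $0$ | $3\alpha+3\kappa$ |
| $Z_1v^2,\ (Z_1Y)v,\ Z_1Y^2,\ \Theta_2,\ Z_1$ | $-\frac12-\kappa$ | $2\alpha+\frac12+3\kappa$ |
| $u\succ Z_2,\ u\Theta_1,\ \operatorname{com}(u,U,Z_2)$ | $-\frac12-2\kappa$ | $\alpha+\frac12$ |
| $Z_2\circ(Pw+3D(u))$ | $0$ | $\alpha+1+2\kappa$ |

In every row $\gamma\ge1-\alpha-4\kappa$. Estimate (7) applies with $\beta=\frac12+3\kappa$ to the first row, and with $\beta=1+3\kappa$ to the others.

These bounds use $v$ only up to regularity $\frac12+2\kappa$, and $Pw$ and $D(u)$ only up to regularity $1+2\kappa$. They use time increments only in $L^\infty$. Thus $\kappa$ derivatives are spare at every explicit occurrence of $P$. Replacing one $P$ by $P_N-P_L$ gains a factor $L^{-\kappa}$ and lowers $\gamma$ by at most $\kappa$. Replacing a component of $\Xi$ by the corresponding difference gains $L^{-\theta}$.

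All terms are multilinear. Put $\eta=CR^3T^{(1-\alpha-5\kappa)/4}$. On a ball of radius $O(R)$, the nonlinear part of (6) has norm and Lipschitz constant at most $\eta$. It changes by at most $\eta L^{-\theta}$ when $N$ is replaced by $L$.

Since $R\ge2$, we can choose $q$ so that $\eta\le\frac12$. The contraction principle gives all the claims. ∎

**Definition 5.** A *solution* is a path $X=Z+Y_\infty+\psi$, with $\psi$ continuous in $\mathcal C^{-\alpha}$, that has the following property. For every $t_0$ there is $T>0$ such that, on $[t_0,t_0+T]$, $\psi$ is the first component of a solution in $\mathcal X$ of (6), with $N=\infty$, $g=0$, initial time $t_0$ and datum $\psi(t_0)$.

This is the usual paracontrolled notion. Any two elements of $\mathcal X$ lie in a common ball, so the contraction estimate gives uniqueness for a short time. By continuity, a solution is determined by its initial value.

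## 5. The a priori bound

In this section $g=0$ and all cutoffs are finite. The mean $m$ of $\psi$ is constant in time and equals that of $X_N$. Put
$$|f|_*^2=\sum_{k\ne0}|k|^{-2}|\hat f(k)|^2,\qquad E_L(f)=\int\tfrac12|\nabla f|^2+\tfrac14(P_Lf)^4.$$
Since $f$ and $P_Lf$ have the same mean,
$$\|f\|_{-\alpha}^2\lesssim\|f\|_{H^1}^2\lesssim1+E_L(f).\tag{9}$$

**Lemma 6.** There are stationary processes $B_L\ge1$ with the following properties.

* For every $\varepsilon>0$, the variable $\sup_L\sup_{0\le t\le1}L^{-\varepsilon}B_L(t)$ has all moments finite.
* Let $\psi$ solve (5) with cutoff $L$, let $\eta\in H^1$ have the same mean, and let $0<\delta<1$. Then, after the initial time,
$$\frac12\frac d{dt}|\psi-\eta|_*^2+(1-\delta)E_L(\psi)\le(1+\delta)E_L(\eta)+C_\delta B_L.\tag{10}$$

*Proof.* Write $F=v^3+A_2v^2+A_1v+A_0$, where
$$A_2=3Z_1+3Y,\qquad A_1=3Z_2+6Z_1Y+3Y^2+b_L+\sigma,$$
$$A_0=3Y\prec Z_2+3Y\succ Z_2+\Theta_2+3Z_1Y^2+Y^3+b_LY+\sigma(Z_1+Y).$$
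Define
$$B_L^{1/12}=1+\|A_2\|_{-2/3}+\|A_1\|_{B^{-1}_{\infty,1}}+\|A_0\|_{B^{-1}_{\infty,1}}.$$
The $A_i$ have frequencies at most $3L$, so $\|A_i\|_{B^{-1}_{\infty,1}}\lesssim L^{\varepsilon}\|A_i\|_{-1-\varepsilon}$ for every $\varepsilon>0$. Also $b_L\lesssim1+\log L$ by (3). The first property follows from Lemma 3, used with an arbitrarily small loss of regularity.

Let $z=P_L(\psi-\eta)$. Since $\psi-\eta$ has mean zero and $E_L$ is convex,
$$\begin{aligned}\frac12\frac d{dt}|\psi-\eta|_*^2&=-\langle-\Delta\psi+P_LF,\psi-\eta\rangle\\&\le E_L(\eta)-E_L(\psi)+\sum_{j=0}^2|\langle A_j,v^jz\rangle|.\end{aligned}$$
Put $\mathcal E=1+E_L(\psi)+E_L(\eta)$. Both $v$ and $z$ are $O(\mathcal E^{1/4})$ in $L^4$ and $O(\mathcal E^{1/2})$ in $H^1$. Hence
$$\|z\|_{W^{1,1}}+\|vz\|_{W^{1,1}}+\|v^2z\|_{L^1}\lesssim\mathcal E^{3/4},\qquad\|v^2z\|_{W^{1,1}}\lesssim\mathcal E.$$
From $\|\Delta_jf\|_{L^1}\lesssim\min(\|f\|_{L^1},2^{-j}\|f\|_{W^{1,1}})$ we get
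$$|\langle A,f\rangle|\lesssim\|A\|_{B^{-1}_{\infty,1}}\|f\|_{W^{1,1}},\qquad|\langle A,f\rangle|\lesssim\|A\|_{-2/3}\|f\|_{L^1}^{1/3}\|f\|_{W^{1,1}}^{2/3}.$$
The sum over $j$ is therefore at most $CB_L^{1/12}\mathcal E^{11/12}\le\delta\mathcal E+C_\delta B_L$. ∎

Taking $\eta=m$ shows that the equations with finite cutoff have global solutions.

The constants $\theta$ and $q$ are already fixed. Now set
$$p=\frac{2q+2}\theta,\qquad\delta=\frac1{16q},\qquad K'=\sup_L\sup_{0\le t\le1}L^{-1/(2p)}B_L(t),$$
$$\Lambda=M_0+K+K'^2+m^4,$$
where $M_0\ge C_0+4$ is a large deterministic constant. Then $\Lambda$ has all moments finite.

**Proposition 7.** Let $\Lambda\le M\le N^{1/p}$ and $\ell=M^{-1/2}$. Suppose that $\psi_N$ has mean $m$, solves (5) on $[t-\ell,t]\subset[0,1]$, and satisfies $\|\psi_N\|_{-\alpha}\le M$ there. Then
$$\|\psi_N(t)\|_{-\alpha}\le M/8.$$

*Proof.* Constants in this proof depend only on $\alpha$, $\sigma$ and $\chi$.

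*Step 1: shadowing.* Divide $[t-\ell,t]$ into $k=\lceil M^q\rceil$ intervals $[t_i,t_{i+1})$ of length $h=\ell/k$. Then
$$M^{-q-1}\le h\le\min(M^{-q},\ell/2).$$
Let $L$ be the least power of two with $L\ge M^p$. Then $L\le N$ and $B_L\le2K'M^{1/2}\le2M$.

On $[t_i,t_{i+1})$, let $\phi$ be the solution of (5) with cutoff $L$ and $\phi(t_i)=\psi_N(t_i)$. Proposition 4(c), with $R=M$, gives
$$\|\phi-\psi_N\|_{-\alpha}\le L^{-\theta}\le M^{-2q-2}.\tag{11}$$
Write $e(s)=E_L(\phi(s))$. Take either $\eta=m$, or $\eta=\phi(s)$ with $s$ not a grid point.

At each grid point, $|\phi-\eta|_*^2$ jumps by at most $CML^{-\theta}$. The jumps sum to at most $CkM^{-2q-1}\le Ch$. Integrating (10) over $[s,t]$ therefore gives
$$(1-\delta)\int_s^te\le\tfrac12|\phi(s)-\eta|_*^2+(t-s)\big[(1+\delta)E_L(\eta)+CM\big]+Ch.\tag{12}$$

*Step 2: an integrated bound.* Take $\eta=m$, so that $E_L(\eta)\le M$. With $s=t-\ell$, (12) gives $\int_{t-\ell}^te\lesssim M^2$. Hence $e(s)\lesssim M^{5/2}$ for some $s\in[t-\ell,t-\ell/2]$. At this time, since $1-\alpha>\theta$,
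$$|\phi(s)|_*\le\|P_L\phi(s)\|_{L^2}+|(1-P_L)\phi(s)|_*\lesssim e(s)^{1/4}+L^{-(1-\alpha)}M\lesssim M^{5/8}.$$
A second use of (12), starting from this $s$, yields
$$\int_{t-\ell/2}^te\lesssim M^{5/4}.\tag{13}$$

*Step 3: the energy cannot concentrate in time.* Now take $\eta=\phi(s)$. The first term on the right of (12) vanishes. Put $\tilde e=e+C_1M$, with $C_1$ so large that $2\delta C_1M$ absorbs the term $CM$. For almost every $s$ we obtain
$$(1-\delta)\int_s^t\tilde e\le(1+\delta)(t-s)\tilde e(s)+Ch.$$
Let $\vartheta=(1-\delta)/(1+\delta)$ and $H(s)=\int_s^t\tilde e-C_2h$, where $C_2=C/(1-\delta)$. The function $H$ is absolutely continuous, and the last inequality says
$$\vartheta H(s)+(t-s)H'(s)\le0.$$
Thus $(t-s)^{-\vartheta}H(s)$ is nonincreasing. Compare its values at $t-\ell/2$ and $t-h$, and use (13):
$$\frac1h\int_{t-h}^te\lesssim1+\frac1h\Big(\frac h\ell\Big)^{\vartheta}M^{5/4}=1+k^{1-\vartheta}M^{7/4}\lesssim M^{15/8}.$$
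In the last step we used $1-\vartheta\le2\delta=1/(8q)$.

*Step 4: return to $\psi_N$.* Choose $s\in(t-h,t)$ with $e(s)\lesssim M^{15/8}$. By (9) and (11), $\|\psi_N(s)\|_{-\alpha}\lesssim M^{15/16}$. Since $t-s\le M^{-q}$, Proposition 4(a) gives $\|\psi_N(t)\|_{-\alpha}\le CM^{15/16}$. This is at most $M/8$ once $M_0$ is large enough. ∎

**Corollary 8.** Let $R\ge\max(\Lambda,\|\psi_N(0)\|_{-\alpha})$ and $N\ge(4R^{2q})^p$. Then
$$\|\psi_N(t)\|_{-\alpha}\le\min\big(R^{2q},\Lambda t^{-2}\big)\qquad(0<t\le1).$$
The same holds from any initial time $s\in[0,1)$, with $(t-s)^{-2}$ in place of $t^{-2}$.

*Proof.* On $[0,R^{-q}]$ the norm is at most $C_0R+1<R^{2q}$. Suppose it first reaches $M=R^{2q}$ at a time $t\le1$. Then $t\ge M^{-1/2}$, which contradicts Proposition 7. This proves the first bound.

Next let $t$ maximise $t^2\|\psi_N(t)\|_{-\alpha}$ on $[0,1]$. Put $M=4\|\psi_N(t)\|_{-\alpha}\le N^{1/p}$. On $[t/2,t]$ the norm is at most $M$. If both $M\ge\Lambda$ and $M^{-1/2}\le t/2$ held, Proposition 7 would give $M/4\le M/8$. So $M<\Lambda$ or $Mt^2<4$. In either case $t^2M/4\le\Lambda$. ∎

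## 6. Proof of Theorem 1

### Assertions 1 and 2

Let $x$ range over a bounded set. The data $\psi_N(0)=x-Z(0)-\tilde Y_N(0)$ are then bounded, and converge at rate $N^{-\theta}$. By Corollary 8, the $\psi_N$ are bounded on $[0,1]$, uniformly in $x$ and in large $N$.

We can therefore cover $[0,1]$ by finitely many intervals, independent of $N$ and $x$, on which Proposition 4 applies. Iterating (b) and (c) shows that $\psi_N$ converges in $C([0,1];\mathcal C^{-\alpha})$, uniformly in $x$, and that the limit $\psi$ is Lipschitz in $x$.

Using (b) and (c) from any time $t_0$ identifies $\psi$ with the local solution for $N=\infty$. Repeating the argument on successive unit intervals proves assertion 1.

Letting $N\to\infty$ in Corollary 8 gives, for $t\le1$ and all $x\in\mathcal C_m^{-\alpha}$,
$$\|X(t,x)\|_{-\alpha}\le\Lambda t^{-2}+CK.$$
For $t\ge1$, apply this on $[t-1,t]$ and use stationarity of the noise. This proves assertion 2.

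The flow and Markov properties pass from $X_N$ to $X$, because the convergence is uniform on bounded sets.

### Assertion 3

Fix $R,K_0\ge2$ such that $\Omega_0=\{K\le K_0\}$ has probability $\pi_0>0$. We claim that there is $T_0=T_0(R,K_0)>0$ with the following property. For $T\le T_0$ and $x,y\in\mathcal C_m^{-\alpha}$ of norm at most $R$,
$$d_{TV}\big(\mathcal P_T(x,\cdot),\mathcal P_T(y,\cdot)\big)\le1-\pi_0e^{-(A+\sqrt A)/\pi_0},\qquad A=\frac{C\|x-y\|_{-\alpha}^2}T.\tag{14}$$
Here $d_{TV}$ is normalised to take values in $[0,1]$.

*Construction of a control.* Fix $N<\infty$. Let $X_N(t,x,g)$ be the solution with extra drift $g$. Let $\mathsf J_{s,t}(x,g)$ be the propagator on $\mathcal C^{-\alpha}_0$ of the equation linearised along it.

The derivative of the polynomial in (2) is bounded below. An $H^{-1}$ estimate on the finitely many interacting modes therefore bounds $\mathsf J_{s,t}$ by a constant depending only on $N$. Also, $\mathsf J_{s,t}$ is Lipschitz on bounded sets of $(x,g)$, since it depends on them only through a finite-dimensional ODE.

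Put $x_\lambda=x+\lambda(y-x)$. It follows that the equation
$$\partial_\lambda g_\lambda(t)=-T^{-1}\mathsf J_{0,t}(x_\lambda,g_\lambda)(y-x),\qquad g_0=0,$$
has a unique solution in $C([0,T];\mathcal C_0^{-\alpha})$ for $\lambda\in[0,1]$. This solution is adapted, because the equation on $[0,t]$ involves only the noise up to time $t$. By Duhamel's formula,
$$\partial_\lambda X_N(T,x_\lambda,g_\lambda)=\mathsf J_{0,T}(y-x)+\int_0^T\mathsf J_{s,T}\,\partial_\lambda g_\lambda(s)\,ds=0.$$
Hence $X_N(T,y,g_1)=X_N(T,x,0)$.

Take $T_0=(C(R+K_0))^{-q}$ with $C$ large. On $\Omega_0$, Proposition 4(b) gives $\|\mathsf J_{0,t}(x_\lambda,g)\|\le C_0$ whenever $T\|g\|\le3C_0R$. A continuity argument in $\lambda$ then gives $T\|g_1\|\le C_0\|x-y\|_{-\alpha}$ on $\Omega_0$.

*Change of measure.* Define the adapted process
$$\zeta(t)=2^{-1/2}\,\nabla\Delta^{-1}g_1(t)\ \mathbf 1\big\{T\|g_1(t)\|_{-\alpha}\le C_0\|x-y\|_{-\alpha}\big\}.$$
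Since $\alpha<1$, we have $\int_0^T\|\zeta\|_{L^2}^2\le A$. By Girsanov's theorem, $W'=W+\int_0^\cdot\zeta$ is a cylindrical Wiener process under $\mathcal D\,\mathbb P$, where
$$\log\mathcal D=-\int_0^T\langle\zeta,dW\rangle-\frac12\int_0^T\|\zeta\|_{L^2}^2,\qquad\mathbb E|\log\mathcal D|\le\sqrt A+A.$$
On $\Omega_0$, the solution started from $y$ and driven by $W'$ equals $X_N(T,x)$ at time $T$. Let $\mathcal P^N_t$ be the semigroup of (2). For continuous $\varphi$ with $0\le\varphi\le1$,
$$\mathcal P_T^N\varphi(y)\ge\mathbb E\big[\mathbf 1_{\Omega_0}e^{-|\log\mathcal D|}\varphi(X_N(T,x))\big].$$
It follows that
$$\mathcal P^N_T\varphi(x)-\mathcal P^N_T\varphi(y)\le1-\mathbb E\big[\mathbf 1_{\Omega_0}e^{-|\log\mathcal D|}\big].$$
Apply Jensen's inequality conditionally on $\Omega_0$, and let $N\to\infty$. This proves (14).

*Consequences.* The distance $d_{TV}(\mathcal P_t(x,\cdot),\mathcal P_t(y,\cdot))$ is nonincreasing in $t$. Given $t>0$, choose $\pi_0$ close to $1$, then $T\le t\wedge T_0$, and then $y$ close to $x$. By (14), $x\mapsto\mathcal P_t(x,\cdot)$ is continuous in total variation. This gives the strong Feller property.

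By assertion 2, there is $R$ such that $\mathbb P(\|X(1,x)\|_{-\alpha}\le R)\ge\frac12$ for all $x\in\mathcal C^{-\alpha}_m$. By (14), there are $T,c>0$ such that the distance at time $T$ is at most $1-c$ for data in this ball. Running two independent copies up to time $1$ gives
$$\sup_{x,y\in\mathcal C^{-\alpha}_m}d_{TV}\big(\mathcal P_{1+T}(x,\cdot),\mathcal P_{1+T}(y,\cdot)\big)\le1-c/4.$$
So $\mathcal P_{1+T}$ is a strict contraction on probability measures in total variation. Its unique fixed point is invariant for the whole semigroup, and assertion 3 follows.

### Assertion 4

On the modes $|k|<N$, equation (2) is a non-explosive gradient diffusion with constant mobility $-\Delta$. The other modes are independent Ornstein–Uhlenbeck processes. Hence $\nu_N^m$ is reversible for (2).

Start $X_N$ from $\nu_N^m$, independently of $W$. For fixed $N$, the density of $\nu^m_N$ with respect to $\mu^m$ is bounded, so $\mathbb E|\psi_N(0)|_*^2<\infty$. Use stationarity, (9), and (10) with $\eta=m$. For every $\varepsilon>0$ they give
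$$\int\|\phi\|_{-\alpha}^2\,d\nu_N^m\lesssim1+\limsup_{T\to\infty}\frac1T\int_0^T\mathbb E\,E_N(\psi_N(t))\,dt\lesssim_{m,\varepsilon}N^\varepsilon.$$
Choose $\varepsilon<1/(qp)$. By Markov's inequality, the hypothesis of Corollary 8, with $R=\max(\Lambda,\|\psi_N(0)\|_{-\alpha})$, holds with probability tending to $1$. Evaluating at $t=1$ gives, for every $a>0$,
$$\limsup_{N\to\infty}\nu_N^m(\|\phi\|_{-\alpha}>a)\le\mathbb P(\Lambda+CK>a).$$
The same argument applies with any $\alpha'\in(\frac12,\alpha)$ in place of $\alpha$. By compact embedding, $(\nu_N^m)_N$ is tight in $\mathcal C_m^{-\alpha}$.

For bounded Lipschitz $\varphi$, assertion 1 gives $\mathcal P_t^N\varphi\to\mathcal P_t\varphi$ uniformly on bounded sets. For two such functions, the identity
$$\int\varphi_1\,\mathcal P_t^N\varphi_2\,d\nu_N^m=\int\varphi_2\,\mathcal P_t^N\varphi_1\,d\nu_N^m$$
therefore passes to every subsequential limit. Each limit is reversible, hence invariant, hence equal to $\nu^m$. ∎

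## 7. Proof of Theorem 2

### Data in $\mathcal C^{-\alpha}$

Write $X_N=Z+\psi$ and $v=P\psi$. Then $\psi$ solves the first equation in (5), with
$$F=v^n+\sum_{j<n}A_jv^j,\qquad A_j=\frac1{j!}\,{:}f^{(j)}(Z_1){:}\,.$$
We check the three inputs of the preceding proof.

*Lemma 3.* Bound each covariance by $C\langle k\rangle^{-2+\varepsilon}$ and apply (3) with $d=2$. This gives (4), with right side $N^{-\varepsilon}\langle k\rangle^{-2+C\varepsilon}$, for every Wick power of $Z_1$. So the lemma holds for $\Xi=(Z_1,A_0,\dots,A_{n-1})$, with all regularities equal to $0$.

*Proposition 4.* Take $\kappa<\alpha/20$. Solve the single equation $\psi=\psi^{\rm lin}+JF$ in $\mathcal X^{3/2}$; it replaces (6), also in Definition 5. Estimate (7) applies with $\rho=-\kappa$ and $\lambda=n(\alpha+2\kappa)$, for which $\gamma>\frac12$. The contraction argument is unchanged, with $R^n$ in place of $R^3$.

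*Lemma 6.* Use
$$E_L(\psi)=\int\tfrac12|\nabla\psi|^2+\tfrac1{n+1}(P_L\psi)^{n+1},\qquad B_L=\Big(1+\sum_j\|A_j\|_{L^\infty}\Big)^{n+1}.$$
The moment bound holds because $\|A_j\|_{L^\infty}\lesssim L^\varepsilon\|A_j\|_{-\varepsilon}$. By Hölder's inequality, the error terms are at most $CB_L^{1/(n+1)}\mathcal E^{n/(n+1)}$. This gives (10).

We still have $H^1\subset\mathcal C^{-\alpha}\subset H^{-1}$ and $\|P_L\psi\|_{L^2}\lesssim1+E_L(\psi)^{1/4}$. The derivative of the nonlinearity is still bounded below for fixed $N$. Sections 5 and 6 therefore apply, with $m^{n+1}$ in place of $m^4$ and with $\alpha'\in(0,\alpha)$. This proves the four assertions.

### Data in $H^{-1}$

From now on $N=\infty$, and $C_\omega$ denotes constants depending on the noise and on $m$, but not on the solution.

Let $\psi$ be the remainder of any solution of mean $m$ on $(0,1]$. Corollary 8, in the limit $N\to\infty$ and with initial time tending to $0$, gives $\|\psi(t)\|_{-\alpha}\le\Lambda t^{-2}$. Apply Proposition 4(a) on $[t-R^{-q},t]$ with $R=4\Lambda t^{-2}$. This gives a deterministic $a>0$ such that
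$$\|\psi(t)\|_{3/2}\le C_\omega t^{-a}.\tag{15}$$

Let $\psi'$ be a second such remainder, and put $z=\psi-\psi'$. Locally in $t>0$, $z$ is bounded in $H^1$ and $\partial_tz$ is bounded in $H^{-3}$. So
$$\frac12\frac d{dt}|z|_*^2+\|\nabla z\|_{L^2}^2=-\Big\langle d_n+\sum_{1\le j<n}A_jd_j,\ z^2\Big\rangle,\qquad d_j=\sum_{i=0}^{j-1}\psi^i\psi'^{\,j-1-i}.$$
At time $t$, split $A_j=P_LA_j+(1-P_L)A_j$ with $L\sim t^{-na/\kappa}$. By (15), the high-frequency part $V=\sum_jd_j\,(1-P_L)A_j$ satisfies $\|V\|_{-2\kappa}\le C_\omega$. Since $z$ has mean zero,
$$|\langle V,z^2\rangle|\le C_\omega\|z^2\|_{W^{1,1}}\le C_\omega\|z\|_{L^2}\|\nabla z\|_{L^2}.$$
Since $n$ is odd, $d_n\ge c(|\psi|+|\psi'|)^{n-1}$. Young's inequality then gives the pointwise bound
$$d_n+\sum_j(P_LA_j)d_j\ge-C\Big(1+\sum_j\|P_LA_j\|_{L^\infty}\Big)^{n-1}\ge-C_\omega t^{-1/4}.$$
The last step holds because $A_j\in C([0,1];\mathcal C^{-\varepsilon})$ for every $\varepsilon>0$. Using $\|z\|_{L^2}^2\le|z|_*\|\nabla z\|_{L^2}$, we conclude that
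$$\frac d{dt}|z|_*^2\le C_\omega t^{-1/2}|z|_*^2.$$
The coefficient is integrable at $0$. Gronwall's lemma gives uniqueness and the global Lipschitz bound on $[0,1]$, for solutions that are continuous in $H^{-1}$ at $t=0$. Iteration gives the bound on $[0,T]$.

By density, the solution map extends to all $x\in H^{-1}$ of mean $m$. By (15) and interpolation, the approximating remainders converge in $\mathcal C^{1}$, locally uniformly in $t>0$. So the extension is a solution for positive times, and assertion 2 passes to the limit. Assertion 3 extends by the Markov property at time $1$. ∎
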